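# Codes Correcting Many Deletions: The Zero-Rate Threshold Is at Most 0.478

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many worst-case deletions a binary code of positive rate can correct, and we prove that the fraction is at most $0.478$. Equivalently, every binary code of length $n$ with exponentially many codewords has two codewords with a common subsequence of length $(0.522-o(1))n$. To our knowledge, the best previous upper bound was about $1/2-10^{-40}$. The best known constructions correct any fraction below $\sqrt2-1\approx0.414$.

## I. Introduction

The basic question about deletion codes is how much redundancy is needed to correct $t$ deletions in $n$ bits. For fixed $t$, Levenshtein [1] placed the answer between roughly $t\log_2 n$ and $2t\log_2 n$. Gabrys and Sala [2] constructed two-deletion codes with about $8\log_2 n$ redundant bits and asked how to proceed for general $t$. Guruswami and Håstad [3] lowered their coefficient to $4$, and En Gad [4] proved that the coefficient $2t-1$ is achievable for every fixed $t\ge2$.

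We take up the other end of this trade-off: how large can $t$ be before the redundancy consumes almost the whole codeword? The *zero-rate threshold* $p^*$ is the supremum of all $p$ for which arbitrarily long binary codes, with rate bounded away from zero, correct $pn$ deletions.

Schulman and Zuckerman [5] constructed codes of positive rate for a small $p>0$, and Bukh, Guruswami and Håstad [6] proved that $p^*\ge\sqrt2-1$. Deleting the less frequent symbol shows that $p^*\le1/2$. With list decoding, $1/2$ is the correct threshold [7].

Whether $p^*=1/2$ was a long-standing question. Guruswami, He and Li [8] answered it by proving $p^*\le 1/2-\delta$ with $\delta\approx10^{-40}$. As far as we know, this is the best upper bound to date. It leaves open whether codes can tolerate, for example, $49.999\%$ deletions.

We show that they cannot tolerate $48\%$. Write $\mathrm{LCS}(x,y)$ for the length of a longest common subsequence of $x$ and $y$. A code of length $n$ corrects $t$ deletions exactly when $\mathrm{LCS}(x,y)<n-t$ for all distinct codewords.

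**Theorem 1.** *Let $R,\eta>0$ and let $n$ be sufficiently large. Every $\mathcal C\subseteq\{0,1\}^n$ with $|\mathcal C|\ge2^{Rn}$ contains distinct words $x,y$ with*
$$\mathrm{LCS}(x,y)\ge(0.522-\eta)\,n .$$
*Hence $p^*\le0.478$, and correcting any larger fraction of deletions requires $n-o(n)$ redundant bits.*

**Corollary 2.** *Over an alphabet of size $Q\ge2$, the zero-rate threshold is at most $1-1.044/Q$.*

Theorem 1 removes about a quarter of the interval in which $p^*$ was known to lie. It does not determine $p^*$, and it says nothing new about fixed $t$. The theorem of [8] also covers codes of quasi-polynomial size, whereas ours is stated for positive rate.

The outline of our proof comes from [8]. We find two codewords with the same coarse statistics, shift one of them at random, and use one of two matchings. Our Rules A and B play roles similar to the "blue–yellow" and "green" matchings there. Our regularity step is a version of the regularity lemma for words of Axenovich, Person and Puzynina [9]. What is new is that both words are cut into pieces by the same rule, at a single scale chosen by an intermediate value argument. The problem then becomes an inequality about one probability distribution.

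Section II gives the main ideas. Section III describes a first matching, and Section IV adds a second and proves the inequality. Section V applies it to codes, and Section VI concludes.

## II. Main Ideas and Outline

Let $N_0(u)$ and $N_1(u)$ be the numbers of zeros and ones in a word $u$. The *score* of two words is
$$K(u,v)=\max_{b\in\{0,1\}}\min\{N_b(u),N_b(v)\}.$$
If $u_1,\dots,u_k$ are disjoint substrings of $x$ in left-to-right order, and $v_1,\dots,v_k$ are such substrings of $y$, then
$$\mathrm{LCS}(x,y)\ge\sum_{i=1}^kK(u_i,v_i).\tag{1}$$
All of our matchings have this form.

A *scale* is a positive multiple $\ell$ of $3$. To cut a word at scale $\ell$, read it from the left and close a *piece* as soon as the piece contains $\ell$ zeros or $\ell$ ones. The symbol that reaches $\ell$ is the *leader* of the piece. The other symbol occurs $r\ell$ times, and we call $r\in[0,1)$ the *ratio*. The piece has length $(1+r)\ell$. Fewer than $2\ell$ bits are left at the end, and we discard them.

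**Example 1.** At scale $3$, the word $0100\,1011\,0010\,111\,0$ has four pieces. Their leaders are $0,1,0,1$, and their ratios are $\frac13,\frac13,\frac13,0$.

Suppose that two words have the same piece statistics, spread evenly along their length. Pair the $k$th piece of one word with the $(k+s)$th piece of the other, for a small random shift $s$. Paired pieces then behave like independent samples from one distribution. So we only need to compare the expected score of two independent pieces with the expected length of one.

In a word with long runs, almost all ratios are $0$ at small scales. There are three possibilities as the scale grows.

1. The mean ratio stays well below $1$ up to a large scale. Then the sequence of leaders has a short description. Two codewords share it, and we match their leaders directly.
2. The ratios pass through $1/3$ while widely spread. Then pairing whole pieces beats $1/2$.
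3. The ratios pass through $1/3$ while concentrated. Then we beat $1/2$ by first cutting the pieces with one of the two leaders into thirds.

We need some notation for the last two cases. A *population* is a finite collection of pieces with nonnegative weights and total weight $a>0$. Draw a piece with probability proportional to its weight, and let $r$ be its ratio. For $b\in\{0,1\}$, put
$$p_b=\Pr[\text{leader}=b],\qquad c_b=\mathbb E\big[(1-r)\mathbf 1\{\text{leader}=b\}\big],$$
and put
$$\Lambda=1+\mathbb E r=2-c_0-c_1 .$$
Let $r_0,r_1$ be independent, where $r_b$ has the law of $r$ conditioned on leader $b$. If $p_b=0$, set $r_b=1/3$.

A *rule* divides each piece into *fragments*, which inherit its weight. If the fragments have weights $w(u)$ and total weight $T$, the *yield* of the rule is
$$Y=\frac1T\sum_{u,v}w(u)w(v)K(u,v).$$
This is $T$ times the expected score of two independent fragments. The pieces have total weighted length about $a\ell\Lambda$, so our goal is
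$$Y\ge\gamma\,a\ell\Lambda,\qquad \gamma=0.522 .$$
In Sections III and IV, every piece of the population has scale at least $\ell$. We abbreviate $p=p_0$ and $q=p_1$.

## III. Matching: First Attempt

**Rule A** leaves every piece whole.

**Claim 1.** *Rule A has yield at least $a\ell R_A$, where*
$$R_A=1-2pq\big(1-\mathbb E\max\{r_0,r_1\}\big).$$

*Proof.* Two pieces with the same leader have score at least $\ell$. Two pieces with different leaders and ratios $r,r'$ have score at least $\ell\max\{r,r'\}$. The leaders differ with probability $2pq$. ∎

**Example 2.** Let $p=q=1/2$. Suppose that, for each leader, the ratio is close to $1$ with probability $z$ and is $0$ otherwise. Then
$$\frac{R_A}{\Lambda}\approx\frac{1+2z-z^2}{2(1+z)}.$$
At $z=\sqrt2-1$ this equals $2-\sqrt2$, the value that corresponds to the lower bound of [6].

**Example 3.** Let $p=q=1/2$, and suppose that every ratio equals the same number $r$. Then $R_A=(1+r)/2$ and $\Lambda=1+r$. Rule A gives exactly $1/2$.

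Thus Rule A gains only when the ratios vary, and a second rule is needed.

## IV. An Improved Matching

**Rule B** leaves each piece with leader $0$ whole. It cuts each piece with leader $1$ into three consecutive fragments with equal numbers of ones. **Rule B′** is the same rule with the two symbols exchanged. Define
$$d=\mathbb E\,(1/3-r_0)_+,\qquad e=\mathbb E\,(r_0-1/3)_+,$$
where $z_+=\max\{z,0\}$.

**Claim 2.** *Rule B has yield at least $a\ell R_B$, where*
$$R_B=\frac{1+2q^2-6pq\,d}{1+2q}.$$

*Proof.* The whole pieces have weight $ap$ and the thirds have weight $3aq$, so $T=a(1+2q)$. Two whole pieces score at least $\ell$, using zeros. Two thirds score at least $\ell/3$, using ones. A whole piece of ratio $r$ and a third score at least $\ell\min\{r,1/3\}$, again using ones. Therefore
$$TY\ge a^2\ell\Big(p^2+\tfrac13(3q)^2+2p(3q)\big(\tfrac13-d\big)\Big)=a^2\ell\,(1+2q^2-6pq\,d).\qquad∎$$

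In Example 3 with $r=1/3$, Rule B gives $R_B/\Lambda=9/16$. It loses ground as $d$ grows, which is when Rule A gains.

We will select the scale using the statistic
$$\Phi=\max_{b\in\{0,1\}}\frac{c_b}{\max\{p_b,1/3\}}.$$
When both leaders are common, $\Phi=2/3$ says that the smaller of $\mathbb E r_0$ and $\mathbb E r_1$ equals $1/3$. The floor in the denominator prevents a rare leader from deciding the scale.

In the next three lemmas we assume that $\Phi=2/3$ and that the maximum is attained at $b=1$. Thus
$$c_1=\tfrac23\max\{q,\tfrac13\},\qquad c_0\le\tfrac23\max\{p,\tfrac13\}.\tag{2}$$
Note that $4\gamma/3=0.696$.

**Lemma 3.** *If $q<1/3$, then $R_A\ge\gamma\Lambda$.*

*Proof.* By (2), $c_1=2/9$ and $c_0\le2p/3$. Hence $\Lambda=16/9-c_0$. Since $\mathbb E\max\{r_0,r_1\}\ge\mathbb E r_0=1-c_0/p$, we have $R_A\ge1-2qc_0$. So
$$R_A-\gamma\Lambda\ge0.072-c_0(2q-\gamma).$$
This is positive if $2q\le\gamma$. Otherwise,
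$$c_0(2q-\gamma)\le\tfrac23(1-q)(2q-\gamma).$$
The right side is increasing for $q\le1/3$, and at $q=1/3$ it is less than $0.065$. ∎

Now suppose that $q\ge1/3$. Then (2) gives $\mathbb E r_1=1/3$. By Jensen's inequality,
$$\mathbb E\max\{r_0,r_1\}\ge\mathbb E\max\{r_0,1/3\}=1/3+e.$$
With $A=1-4pq/3$, it follows that
$$R_A\ge A+2pq\,e,\qquad \Lambda=\tfrac43+p(e-d).\tag{3}$$

**Lemma 4.** *If $q>2/3$, then $R_A\ge\gamma\Lambda$.*

*Proof.* Here $pq<2/9$, so $A>19/27>0.696$. By (3),
$$R_A-\gamma\Lambda\ge(A-0.696)+pe(2q-\gamma)+\gamma pd>0.\qquad∎$$

The remaining case uses both rules.

**Lemma 5.** *If $1/3\le q\le2/3$, then $\max\{R_A,R_B\}\ge\gamma\Lambda$.*

*Proof.* Since $p\ge1/3$, (2) gives $\mathbb E r_0\ge1/3$, that is, $e\ge d$. Put
$$B=\frac{1+2q^2}{1+2q},\qquad \theta=\max\Big\{\frac3{4+2q},\ \frac{\gamma}{2q}\Big\}\in(0,1).$$
By (3) and the definition of $R_B$,
$$\begin{aligned}\theta R_A+(1-\theta)R_B-\gamma\Lambda\ \ge\ &\big[\theta A+(1-\theta)B-0.696\big]\\&+p(e-d)(2q\theta-\gamma)+2pq\,d\Big(\theta-\frac{3(1-\theta)}{1+2q}\Big).\end{aligned}$$
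The choice of $\theta$ makes the last two terms nonnegative. It remains to show that $\theta A+(1-\theta)B\ge0.696$.

First let $\theta=3/(4+2q)$. Then
$$\theta A+(1-\theta)B=\frac{2-2q+3q^2}{2+q}.$$
The required inequality is $3q^2-2.696q+0.608\ge0$. It holds because the discriminant $7.268416-7.296$ is negative.

Next let $\theta=0.261/q$. We have $B\ge0.732$, because $2q^2-1.464q+0.268$ has negative discriminant $2.143296-2.144$. Hence
$$\theta A+(1-\theta)B\ge0.732-\theta(0.732-A)=0.732-0.261\Big(\frac43-\frac{4q}3-\frac{0.268}q\Big).$$
The inequality of arithmetic and geometric means gives
$$\frac{4q}3+\frac{0.268}q\ge2\sqrt{1.072/3}>1.1955.$$
So the amount subtracted from $0.732$ is less than $0.261\cdot0.1379<0.036$. ∎

Exchanging the symbols covers the case in which $\Phi$ is attained at $b=0$. Claims 1 and 2 and Lemmas 3–5 now give the inequality we need.

**Lemma 6.** *If a population has $\Phi=2/3$ and all its pieces have scale at least $\ell$, then one of Rules A, B and B′ has yield at least $\gamma a\ell\Lambda$.*

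## V. From Populations to Codewords

We first arrange that small scales are available. Let $\tilde x$ be obtained from $x$ by repeating every bit $D$ times.

**Claim 3.** $\mathrm{LCS}(x,y)\ge\mathrm{LCS}(\tilde x,\tilde y)/D$.

*Proof.* A common subsequence of $\tilde x,\tilde y$ of length $L$ gives positions $i_1\le\dots\le i_L$ of $x$ and $j_1\le\dots\le j_L$ of $y$ with $x_{i_k}=y_{j_k}$. Each position occurs at most $D$ times in its list. Hence $i_{k+D}>i_k$ and $j_{k+D}>j_k$. Keep the indices $k=1,D+1,2D+1,\dots$. ∎

Fix $R>0$ and $0<\varepsilon<1/10$. Choose the following integers in order:

- a scale $\ell_0\ge3/\varepsilon$, and $D=80\ell_0$;
- a scale $M>\max\{\ell_0,4D/R\}$;
- a multiple $W$ of $D$ with $W\ge2M/\varepsilon$;
- an integer $J$, large in terms of $W$ and $\varepsilon$ as required by Lemma 9;
- $I=\lceil J^3/\varepsilon\rceil$.

None of these depends on $n$.

Split each stretched codeword $\tilde x$ into *segments* of $W$ bits. Discard a bounded number of bits at the end so that the number of segments is a multiple of $J^I$. For $0\le i\le I$, the *blocks of level $i$* are the $J^i$ consecutive groups of equally many segments.

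For a block $u$, let $f(u)$ be the vector of relative frequencies of its segments, indexed by $\{0,1\}^W$. Call a block $u$ of level $i<I$ *uniform* if each of its $J$ sub-blocks $u'$ of level $i+1$ satisfies $\|f(u')-f(u)\|_2\le1/J$.

**Lemma 7.** *For every codeword there is a level $i<I$ at which all but an $\varepsilon$ fraction of the blocks are uniform.*

*Proof.* Let $E_i\in[0,1]$ be the mean of $\|f(u)\|_2^2$ over the blocks of level $i$. The vector $f(u)$ is the mean of the vectors of its sub-blocks. So $E_{i+1}-E_i$ is the mean of $\|f(u')-f(u)\|_2^2$ over all blocks $u$ of level $i$ and their sub-blocks $u'$.

For some $i<I$, this difference is at most $1/I$. For a block that is not uniform, the mean over its own sub-blocks exceeds $J^{-3}$. The fraction of such blocks is therefore at most $J^3/I\le\varepsilon$. ∎

Let $f$ be the frequency vector of a block. We always cut each segment separately. For a scale $\ell\le M$, let $\mathcal P_\ell$ be the population consisting of the scale-$\ell$ pieces of each segment $\sigma$, each with weight $f_\sigma$. For $\ell\le M-3$ and $0\le\alpha\le1$, define
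$$\mathcal P_{\ell,\alpha}=(1-\alpha)\mathcal P_\ell+\alpha\mathcal P_{\ell+3}.$$
In each of these populations, the total weighted length of the pieces is at least $W-2M\ge(1-\varepsilon)W$.

**Lemma 8.** *Either $\Lambda(\mathcal P_M)<16/9$, or $\Phi(\mathcal P_{\ell,\alpha})=2/3$ for some scale $\ell_0\le\ell\le M-3$ and some $\alpha\in[0,1]$.*

*Proof.* A segment has at least $W/(4\ell_0)$ pieces at scale $\ell_0$. It has at most $W/D$ changes of symbol, and every piece with positive ratio contains such a change. So at most $1/20$ of the weight of $\mathcal P_{\ell_0}$ has positive ratio, and $c_0+c_1\ge0.95$. Since
$$\max\{p_0,\tfrac13\}+\max\{p_1,\tfrac13\}\le\tfrac43,$$
we obtain $\Phi(\mathcal P_{\ell_0})\ge0.95\cdot\frac34>\frac23$.

If also $\Phi(\mathcal P_M)>2/3$, then some $c_b$ for $\mathcal P_M$ exceeds $2/9$, and $\Lambda(\mathcal P_M)<16/9$. Otherwise, the populations $\mathcal P_{\ell,\alpha}$ form a path from $\mathcal P_{\ell_0}$ to $\mathcal P_M$ along which $\Phi$ is continuous. The intermediate value theorem finishes the proof. ∎

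The next lemma turns a yield into a common subsequence.

**Lemma 9.** *Let $u,v$ be uniform blocks of $m$ segments with the same frequency vector $f$. Suppose one of the three rules has yield $Y$ on $\mathcal P_{\ell,\alpha}$. If $J$ is sufficiently large in terms of $W$ and $\varepsilon$, then*
$$\mathrm{LCS}(u,v)\ge mY-\varepsilon mW.$$

*Proof.* In this proof, implied constants depend only on $W$. Note that $m\ge J$.

In each block, cut the $h$th occurrence of a segment $\sigma$ at scale $\ell+3$ if $\lfloor h\alpha\rfloor>\lfloor(h-1)\alpha\rfloor$, and at scale $\ell$ otherwise. Then apply the rule. This produces fragments $u_1,u_2,\dots$ of $u$ and $v_1,v_2,\dots$ of $v$.

For a word $\tau$, let $w(\tau)$ be the total weight of the fragments equal to $\tau$ when the rule is applied to $\mathcal P_{\ell,\alpha}$. Let $T=\sum_\tau w(\tau)$. Every segment produces between $1$ and $W$ fragments, so $1\le T\le W$.

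By uniformity, the first $j$ segments of either block contain $\sigma$ a number of times that is within $2m/J$ of $jf_\sigma$. They therefore produce $jw(\tau)+O(m/J)$ copies of $\tau$, and $jT+O(m/J)$ fragments in all. Consequently, in either block,
$$\#\{i\le k:\text{the } i\text{th fragment equals }\tau\}=k\,w(\tau)/T+O(m/J)\tag{4}$$
for every $k$ up to the number of fragments. Both blocks have at least $k_0=mT-O(m/J)$ fragments.

Let $S=\lceil m/\sqrt J\rceil$, and choose $s$ uniformly from $\{0,\dots,S-1\}$. Pair $u_k$ with $v_{k+s}$ for $1\le k\le k_0-S$. For each such $k$, (4) gives
$$\Pr_s[v_{k+s}=\tau]=w(\tau)/T+O(J^{-1/2}).$$
Now apply (1), take the expectation over $s$, and use (4) for the fragments of $u$:
$$\begin{aligned}\mathrm{LCS}(u,v)&\ge\sum_{k\le k_0-S}\ \sum_\tau\frac{w(\tau)}TK(u_k,\tau)-O(mJ^{-1/2})\\&\ge\frac mT\sum_{\tau',\tau}w(\tau')w(\tau)K(\tau',\tau)-O(mJ^{-1/2})\\&=mY-O(mJ^{-1/2}).\end{aligned}$$
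For large $J$, the error is at most $\varepsilon mW$. ∎

*Proof of Theorem 1.* Associate the following data with each codeword:

1. a level given by Lemma 7, the set of uniform blocks at that level, and the frequency vector of every block at that level;
2. for each segment, the list of leaders of its pieces at scale $M$.

The first item has $n^{O(1)}$ possible values. Each list in the second item has at most $W/M$ entries, so it has at most $2^{2W/M}$ possible values. The second item thus has at most $2^{2Dn/M}\le2^{Rn/2}$ possible values. For large $n$, two distinct codewords $x,y$ have the same data.

Let $u,v$ be corresponding uniform blocks of $\tilde x,\tilde y$, with $m$ segments each. Apply Lemma 8 to their common frequency vector.

Suppose first that $\mathcal P_M$ has $\Lambda<16/9$, and let $a$ be its total weight. The two blocks have the same sequence of $ma$ leaders at scale $M$. Pair these pieces in order. Since $aM\Lambda\ge(1-\varepsilon)W$, inequality (1) gives
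$$\mathrm{LCS}(u,v)\ge maM\ge\tfrac9{16}(1-\varepsilon)mW.$$

Otherwise, some $\mathcal P_{\ell,\alpha}$ has $\Phi=2/3$. Its pieces have scale at most $\ell+3$, so $a(\ell+3)\Lambda\ge(1-\varepsilon)W$. Also $\ell/(\ell+3)\ge1-\varepsilon$. By Lemma 6, some rule has yield at least $\gamma(1-\varepsilon)^2W$. Lemma 9 then gives
$$\mathrm{LCS}(u,v)\ge\big(\gamma(1-\varepsilon)^2-\varepsilon\big)mW.$$

In both cases $\mathrm{LCS}(u,v)\ge(\gamma-3\varepsilon)mW$. Concatenating over the uniform blocks, we obtain
$$\mathrm{LCS}(\tilde x,\tilde y)\ge(\gamma-4\varepsilon)Dn-O(1).$$
By Claim 3, $\mathrm{LCS}(x,y)\ge(\gamma-4\varepsilon)n-O(1)$. Choosing $\varepsilon<\eta/4$ completes the proof. ∎

*Proof of Corollary 2.* Let a $Q$-ary code of length $n$ have at least $2^{Rn}$ words. In each word, the two most frequent symbols occupy $n'\ge2n/Q$ positions. For large $n$, at least $2^{Rn/2}$ codewords agree on this pair of symbols and on $n'$. Delete all other symbols from these codewords.

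If two of the resulting words coincide, the corresponding codewords have a common subsequence of length $n'$. Otherwise we have a binary code of length $n'$ with at least $2^{Rn'/2}$ words, and Theorem 1 applies. In both cases, two codewords have a common subsequence of length at least $(1.044-o(1))n/Q$. ∎

## VI. Conclusion

We proved that binary codes of positive rate cannot correct more than a $0.478$ fraction of deletions. Together with [6], this gives
$$0.414<p^*\le0.478.$$
The proof uses a single scale in each block and matches only one symbol within each pair of fragments.

The exact value of $p^*$ remains open. Example 2 shows that Rule A reaches the constant of [6] on some populations. On the population of Example 3 with $r=1/3$, however, our rules guarantee only $9/16<2-\sqrt2$. A natural next step is to add the gains from several scales.

For large alphabets, Corollary 2 and the construction of [6] place the threshold between $1-2/(Q+\sqrt Q)$ and $1-1.044/Q$. Our argument uses only two of the $Q$ symbols. It would be interesting to know whether using all of them gives $1-(2-o(1))/Q$.

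## References

[1] V. I. Levenshtein, "Binary codes capable of correcting deletions, insertions, and reversals," *Soviet Physics Doklady*, vol. 10, 1966.

[2] R. Gabrys and F. Sala, "Codes correcting two deletions," *IEEE Trans. Inf. Theory*, vol. 65, 2019; arXiv:1712.07222.

[3] V. Guruswami and J. Håstad, "Explicit two-deletion codes with redundancy matching the existential bound," *IEEE Trans. Inf. Theory*, vol. 67, 2021.

[4] E. En Gad, "Polynomially larger deletion codes by linear hashing of substring counts," arXiv:2609.19493, 2026.

[5] L. J. Schulman and D. Zuckerman, "Asymptotically good codes correcting insertions, deletions, and transpositions," *IEEE Trans. Inf. Theory*, vol. 45, 1999.

[6] B. Bukh, V. Guruswami, and J. Håstad, "An improved bound on the fraction of correctable deletions," *IEEE Trans. Inf. Theory*, vol. 63, 2017.

[7] V. Guruswami, B. Haeupler, and A. Shahrasbi, "Optimally resilient codes for list-decoding from insertions and deletions," in *Proc. STOC*, 2020.

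[8] V. Guruswami, X. He, and R. Li, "The zero-rate threshold for adversarial bit-deletions is less than 1/2," *IEEE Trans. Inf. Theory*, vol. 69, 2023.

[9] M. Axenovich, Y. Person, and S. Puzynina, "A regularity lemma and twins in words," *J. Combin. Theory Ser. A*, vol. 120, 2013.
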